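# Langlands–Shahidi factors and the local Langlands correspondence for general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shahidi attached local $L$-, $\varepsilon$- and $\gamma$-factors to generic representations of Levi subgroups of quasi-split $p$-adic groups. When the Levi subgroup is built from general linear groups, the local Langlands correspondence gives a second family of factors. We show that the two families coincide, with no condition on $p$. In particular, the correspondence preserves the exterior cube factors of $\mathrm{GL}_6$, $\mathrm{GL}_7$ and $\mathrm{GL}_8$. The proof combines a moment map computation of local coefficients with potential automorphy.

## 1. Introduction

This paper identifies the Langlands–Shahidi factors [Sh90] of representations of general linear groups with the Artin factors of their parameters [HT, He00].

### 1.1. Notation

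Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\mathfrak o$, uniformizer $\varpi$, residue cardinality $q$ and Weil group $W_F$. Let $\psi_F$ be a non-trivial additive character of $F$. Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements. For a Weil–Deligne representation $V$ we put
$$\gamma(s,V,\psi_F)=\varepsilon(s,V,\psi_F)\,L(1-s,V^\vee)/L(s,V).$$

We use the same letter for an $F$-group and its $F$-points, and gothic letters for Lie algebras. Representations are smooth and complex, and parabolic induction is normalized. The central character of $\pi$ is $\omega_\pi$.

### 1.2. The two families of factors

Let $G$ be a connected quasi-split reductive group with Borel subgroup $B=TU$, and let $P=MN$ be a standard parabolic subgroup. We always assume:

$(*)$ no simple factor of $G$ is of outer type ${}^2A_{2n}$.

The $L$-group ${}^LM$ acts on the Lie algebra $\hat{\mathfrak n}$ of the dual unipotent radical. For a subrepresentation $r\subseteq\hat{\mathfrak n}$ and an irreducible generic representation $\pi$ of $M$, Shahidi defined $\gamma(s,\pi,r,\psi_F)$, $L(s,\pi,r)$ and $\varepsilon(s,\pi,r,\psi_F)$. See Section 2.

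Let $H=\prod_j \mathrm{Res}_{E_j/F}\mathrm{GL}_{n_j}$, and let $\iota\colon M\to H$ be a homomorphism inducing an isomorphism of adjoint groups. Then $R:=r\circ{}^L\iota$ is a representation of ${}^LH$. An irreducible representation $\tau$ of $H$ has a Langlands parameter $\varphi_\tau$, and $R\circ\varphi_\tau$ is a Weil–Deligne representation.

The pull-back $\tau\circ\iota$ is a finite direct sum of irreducible representations [Si]. If $\tau$ is generic, then for each generic character of $U\cap M$ exactly one summand is generic for that character.

### 1.3. Statement of the main theorem

**Main Theorem.** *Let $\tau$ be an irreducible generic representation of $H$, and let $\pi$ be an irreducible generic summand of $\tau\circ\iota$. Then*

*(i) $\gamma(s,\pi,r,\psi_F)=\gamma(s,R\circ\varphi_\tau,\psi_F)$;*

*(ii) $L(s,\pi,r)=L(s,R\circ\varphi_\tau)$ and $\varepsilon(s,\pi,r,\psi_F)=\varepsilon(s,R\circ\varphi_\tau,\psi_F)$.*

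*Remarks.*

1. Exceptional groups give the following representations, among others.

   | $G$ | $R$ |
   |---|---|
   | $E_6,E_7,E_8$ | $\wedge^3$ of $\mathrm{GL}_n$, $n=6,7,8$ |
   | $E_6,E_7,E_8$ | $\wedge^2\otimes\mathrm{std}$ of $\mathrm{GL}_n\times\mathrm{GL}_2$, $n=5,6,7$ |
   | $E_7,E_8$ | $\wedge^2\otimes\mathrm{std}$ of $\mathrm{GL}_5\times\mathrm{GL}_n$, $n=3,4$ |
   | $E_6,E_7,E_8$ | the triple product of $\mathrm{GL}_2\times\mathrm{GL}_3\times\mathrm{GL}_n$, $n=3,4,5$ |
   | $F_4$ | $\mathrm{Sym}^2\otimes\mathrm{std}$ of $\mathrm{GL}_3\times\mathrm{GL}_2$ |
   | ${}^2E_6$ | $\mathrm{Asai}\otimes\mathrm{std}$ of $\mathrm{Res}_{E/F}\mathrm{GL}_3\times\mathrm{GL}_2$ |

2. The theorem was known for Rankin–Selberg factors [Sh84, HT, He00]. Henniart [He10] treated $\wedge^2$, $\mathrm{Sym}^2$ and the Asai representation up to a root of unity. Exact equality is due to Cogdell–Shahidi–Tsai [CST] for $\wedge^2$ and $\mathrm{Sym}^2$, to She [She] for their twists, and to Shankman [Sk] for the Asai representation. Some cases of small rank follow from functoriality, as in [KiS]. For Levi subgroups of our kind, the groups excluded by $(*)$ give only Rankin–Selberg and Asai factors.

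3. The general problem is discussed in [Sh12], and the exterior cube is raised in the introduction of [CST]. Deng and She [DS] recently proved that the exterior cube $\gamma$-factors of $\mathrm{GL}_6$ are stable under highly ramified twists. As far as we know, equality with Artin factors was open for each of $n=6,7,8$.

4. The method of [CST] needs more than stability. It uses Brauer's theorem to write a parameter as a virtual sum of monomial representations, which may have larger dimension, and Shahidi's exterior cube factors do not exist beyond $\mathrm{GL}_8$. We use instead the fact that the weights of $r$ are distinct roots. This lets us globalize $\tau$ so that $R$ gives a *regular* compatible system, to which a theorem of Patrikis and Taylor [PT] applies. The comparison of functional equations follows Deligne [De] and the function field argument of Gan and Lomelí [GL].

5. Our local method is adapted from Loke and Ma [LM, §§6–9]. They compute the occurrence of a $K$-type in the Weil representation by localizing it near a fibre of a moment map. We do this for a parabolically induced representation, where the fibre is a single point. It gives the stability statement that we need as a tool, without any analysis of Bessel functions.

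6. We do not prove the corresponding statement for Levi subgroups with factors of other types, such as $D_7$ or $E_7$ in $E_8$. For these we have only Theorem 6.1, which assumes that a suitable compatible system exists.

### 1.4. Organization of the paper

Sections 2 and 3 state the results that we quote. In Section 4 we study the fibre of the moment map, and in Section 5 we use it to evaluate local coefficients of highly ramified twists. Section 6 compares the two functional equations. Section 7 constructs the global objects and finishes the proof.

## 2. Preliminary: Langlands–Shahidi factors

### 2.1. Local coefficients

Let $A$ be the maximal split torus of $T$, let $\Delta$ be the set of simple roots of $A$, and let $\mathfrak g^\alpha$ denote the root spaces. A bar denotes an opposite subgroup. We write $U_M=U\cap M$ and $B_M=B\cap M$, and $Z_M$ is the center of $M$.

Fix a non-degenerate invariant symmetric form $\mathbb B$ on $\mathfrak g$. The generic characters of $U$ are
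$$\psi(\exp X)=\psi_F(\mathbb B(f,X)),\qquad f=\sum_{\alpha\in\Delta}f_\alpha,\quad 0\ne f_\alpha\in\mathfrak g^{-\alpha}.$$
The component $f_M$ of $f$ in $\mathfrak m$ is a regular nilpotent element of $\mathfrak m$.

Let $w=w_Gw_M$, where $w_G$ and $w_M$ are the longest Weyl elements. Let $P'=M'N'$ be the standard parabolic subgroup with $M'=wMw^{-1}$ and $N'=w\bar Nw^{-1}$. Choose a representative $\dot w$ with $\mathrm{Ad}(\dot w)f_M=f_{M'}$, for example the Tits representative for the pinning defined by $f$. The open double coset in $P\backslash G/U$ is $P\dot w^{-1}N'\cong P\times N'$.

Let $\sigma$ be an irreducible representation of $M$ with a non-zero $\psi$-Whittaker functional $\lambda$. The induced representations $I_P(\sigma)$ and $I_{\bar P}(\sigma)$ carry the Whittaker functionals
$$\Lambda_P(\Phi)=\int_{N'}\lambda(\Phi(\dot w^{-1}x))\,\psi(x)^{-1}dx,\qquad \Lambda_{\bar P}(h)=\int_N\lambda(h(x))\,\psi(x)^{-1}dx.$$
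These integrals stabilize over large compact open subgroups [CS].

Let $\mathcal A\colon I_P(\sigma)\to I_{\bar P}(\sigma)$ and $\mathcal A^-\colon I_{\bar P}(\sigma)\to I_P(\sigma)$ be the standard intertwining operators. Thus $(\mathcal A^-h)(g)=\int_Nh(xg)\,dx$, which converges on a non-empty open set of unramified twists of $\sigma$. The local coefficients [Sh81] are defined by
$$\Lambda_P=C_\psi(\sigma)\,\Lambda_{\bar P}\circ\mathcal A,\qquad \Lambda_{\bar P}=C^-_\psi(\sigma)\,\Lambda_P\circ\mathcal A^-.\tag{2.1}$$
They are rational functions of the unramified twist. The map $\Phi\mapsto\Phi(\dot w^{-1}\,\cdot\,)$ shows that
$$C_\psi(\sigma)=C^-_\psi(\sigma\circ\mathrm{Ad}\,\dot w^{-1}),\tag{2.2}$$
where the right side is formed for $P'$ with the representative $\dot w^{-1}$.

### 2.2. The $\gamma$-factors

Suppose $P$ is maximal. Then $\hat{\mathfrak n}=r_1\oplus\dots\oplus r_m$ with each $r_i$ irreducible. The weights of $r_i$ are the absolute coroots $\beta^\vee$ with $\langle\tilde\alpha,\beta^\vee\rangle=i$, where $\tilde\alpha$ is a suitable positive multiple of $\det\mathrm{Ad}|_{\mathfrak n}$. Put $\pi_s=\pi\otimes|\tilde\alpha|^s$.

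For general $P$, each irreducible summand of $\hat{\mathfrak n}$ is an $r_i$ for a Levi subgroup of $G$ in which $M$ is maximal. The factor for $r\subseteq\hat{\mathfrak n}$ is the product of the factors for its irreducible summands.

We use the following properties. See [Sh90, Theorem 3.5 and §4] and [Sh10, Chapter 8], together with [KeS] for (G1) and [Ar] for (G5). Some sources interchange $r$ and $r^\vee$; our convention is fixed by (G1).

- **(G1)** If $\pi$ is a generic constituent of $I^M_{B_M}(\mu)$, then $\gamma(s,\pi,r,\psi_F)=\gamma(s,r\circ\varphi_\mu,\psi_F)$. Here $\varphi_\mu$ is the parameter of the character $\mu$ of $T$.
- **(G2)** If $\pi$ embeds in the representation induced from an irreducible generic representation $\pi'$ of a standard Levi subgroup $L\subseteq M$, then $\gamma(s,\pi,r,\psi_F)=\gamma(s,\pi',r|_{{}^LL},\psi_F)$.
- **(G3)** If $r$ is irreducible with a weight $\beta^\vee$, and $x\in X^*(M)_F\otimes\mathbb C$, then $\gamma(s,\pi\otimes|x|,r,\psi_F)=\gamma(s+\langle x,\beta^\vee\rangle,\pi,r,\psi_F)$.
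- **(G4)** Let $P$ be maximal. Given $\psi$, $\psi_F$, $\dot w$ and the measures, there are $c\in\mathbb C^\times$ and $z\in Z_M$ such that, for all $\psi$-generic $\pi$,
 $$C_\psi(\pi_s)=c\,\omega_{\pi_s}(z)\prod_{i=1}^m\gamma(is,\pi,r_i,\psi_F).$$
 The element $z$ accounts for the choice of Weyl representatives.
- **(G5)** Let $P$ be maximal and $2\le i\le m$. There is a quasi-split group $G^{(i)}$, with $M$ as a maximal Levi subgroup, whose coroots are the $\beta^\vee$ with $i\mid\langle\tilde\alpha,\beta^\vee\rangle$. Its representations are $r_i,r_{2i},\dots$, and its first factor is $\gamma(s,\pi,r_i,\psi_F)$.
- **(G6)** Let $\mathbf P=\mathbf{MN}$ be maximal in a quasi-split group over a number field $k$. Let $\Pi$ be a globally generic cuspidal representation of $\mathbf M(\mathbb A_k)$, and let $\prod\psi_v$ be a non-trivial character of $\mathbb A_k/k$. For every large finite set $S$ of finite places,
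 $$L^S(s,\Pi,r_i)=\prod_{v\in S\text{ or }v\mid\infty}\gamma(s,\Pi_v,r_i,\psi_v)\cdot L^S(1-s,\Pi,r_i^\vee).$$

Condition $(*)$ says that a Galois element which fixes a root of the dual group acts trivially on that root space. It therefore passes to Levi subgroups, to localizations and to the groups $G^{(i)}$. It ensures that no quadratic twist appears in (G5).

### 2.3. The $L$- and $\varepsilon$-factors

For tempered $\pi$, write
$$\gamma(s,\pi,r,\psi_F)=\varepsilon(s,\pi,r,\psi_F)\,Q_1(q^{-s})/Q_2(q^{s-1})$$
in lowest terms. Here the $Q_i$ are polynomials with $Q_i(0)=1$, and the $\varepsilon$-factor is a monomial in $q^{-s}$. Then $L(s,\pi,r)=Q_1(q^{-s})^{-1}$. For other $\pi$, the factors are defined from the Langlands data of $\pi$ by the rules in (G2) and (G3). See [Sh90, §7].

## 3. Preliminary: Compatible systems

### 3.1. Functional equations

Let $k$ be a totally real or imaginary CM field. Let $k^+$ be its maximal totally real subfield and $\mathcal G_k$ its absolute Galois group. We use weakly compatible systems $\mathcal R=\{\mathcal R_\lambda\}$ of $\ell$-adic representations of $\mathcal G_k$ as in [BLGGT, §5.1] and [PT, §1], with the coefficient field embedded in $\mathbb C$.

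We call $\mathcal R$ *admissible* if it has the following three properties.

(a) It is pure of some weight.

(b) It is regular: at each embedding of $k$, its Hodge–Tate numbers are distinct.

(c) It is totally odd polarized. This means that there is a compatible system of characters $\mu_\lambda$ of $\mathcal G_{k^+}$ and, for each complex conjugation $c\in\mathcal G_{k^+}$, a non-degenerate symmetric pairing with
$$\langle\mathcal R_\lambda(g)x,\mathcal R_\lambda(cgc)x'\rangle=\mu_\lambda(g)\langle x,x'\rangle\qquad(g\in\mathcal G_k).\tag{3.1}$$
For imaginary $k$ one also requires $\mu_\lambda(c)=-1$ for every $c$. It then suffices to find the pairing for one $c$ [BLGGT, §2.1].

Let $\prod\psi_v$ be the standard character of $\mathbb A_k/k$.

**Theorem 3.1** ([PT, Corollary 2.2]). *Let $\mathcal R$ be admissible. At each finite place $v$, the Frobenius semisimple Weil–Deligne representation $\mathcal R_v$ attached to $\mathcal R_\lambda$ is independent of $\lambda$. For every large finite set $S$ of finite places, $L^S(s,\mathcal R)$ continues meromorphically and*
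$$L^S(s,\mathcal R)=\gamma_\infty(s,\mathcal R)\prod_{v\in S}\gamma(s,\mathcal R_v,\psi_v)\cdot L^S(1-s,\mathcal R^\vee).$$
*The archimedean term $\gamma_\infty$ depends only on the weight, the Hodge–Tate numbers and the action of the complex conjugations in $\mathcal G_k$.*

Let $\eta$ be a Hecke character of finite order which is trivial at the infinite places. Then $\mathcal R\otimes\eta$ is admissible and has the same $\gamma_\infty$. Indeed, (3.1) holds with the same pairing. The multiplier is multiplied by $\eta^2$ if $k$ is real, and by $\eta|_{\mathbb A_{k^+}^\times}$ if $k$ is imaginary.

### 3.2. Automorphic compatible systems

Now let $k$ be imaginary, and let $\mathrm{cyc}$ denote the cyclotomic character.

**Theorem 3.2** ([BLGGT, Theorem 2.1.1], [Ca]; see [PT, §1]). *Let $\Sigma$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbb A_k)$ of weight $(a_{\varsigma,i})$. There is an admissible system $\mathcal R$ of weight $n-1$ such that $\mathcal R_v$ is the parameter of $\Sigma_v\otimes|\det|^{(1-n)/2}$ for all finite $v$. Its multiplier restricts to $\mathrm{cyc}^{1-n}$ on $\mathcal G_k$. Its Hodge–Tate numbers at an embedding $\varsigma$ are $a_{\varsigma,i}+n-i$.*

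Suppose that $k/k^+$ is unramified at all finite places and that $4\mid[k^+:\mathbb Q]$. Then there is a unitary group $\mathrm U_n$ for $k/k^+$ which is compact at infinity and quasi-split at all finite places.

**Theorem 3.3** ([La, Corollaire 5.3]). *Every automorphic representation of $\mathrm U_n$ has a conjugate self-dual isobaric base change to $\mathrm{GL}_n(\mathbb A_k)$. It agrees with the local base change at the infinite places and at the split places.*

## 4. Highly ramified twists I: the fibre of the moment map

In Sections 4 and 5, $M$ is an arbitrary standard Levi subgroup.

### 4.1. Lattices

Choose a lattice $\mathfrak g_0\subset\mathfrak g$ which is the direct sum of its intersections with $\mathfrak t$ and the $\mathfrak g^\alpha$. Put $\mathfrak g_j=\varpi^j\mathfrak g_0$, and $\mathfrak s_j=\mathfrak s\cap\mathfrak g_j$ for a subspace $\mathfrak s$.

After shrinking $\mathfrak g_0$, the Campbell–Hausdorff formula gives the following for $j\ge0$.

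- $G_j=\exp\mathfrak g_j$ is a compact open subgroup, and $\log(\exp X\exp Y)\in X+Y+\mathfrak g_{2j}$ for $X,Y\in\mathfrak g_j$.
- $S_j:=S\cap G_j$ equals $\exp\mathfrak s_j$ for every algebraic subgroup $S$.
- $G_j=N_jM_j\bar N_j=\bar N_jM_jN_j$ and $M_j=U_{M,j}T_j\bar U_{M,j}$.

### 4.2. The fibre

Fix $\Gamma$ in the center of $\mathfrak m$ whose centralizer in $G$ is $M$, and put
$$\xi=\Gamma+f.$$
Let $\mathcal N$ be the nilpotent cone of $\mathfrak m$. The set $\Gamma+\mathcal N+\mathfrak n$ is stable under $P$. We consider the moment map
$$P\backslash\bigl(G\times(\Gamma+\mathcal N+\mathfrak n)\bigr)\longrightarrow\mathfrak g,\qquad(g,Y)\mapsto\mathrm{Ad}(g^{-1})Y.$$
The next lemma says that its fibre over $\xi$ is one point, and locates that point.

**Lemma 4.1.** *There is $x_0\in N'$ such that $g_0:=\dot w^{-1}x_0$ has the following properties.*

*(i) $\{g\in G:\mathrm{Ad}(g)\xi\in\Gamma+\mathcal N+\mathfrak n\}=Pg_0$.*

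*(ii) $g_0\in U Z_M\bar U$.*

*Proof.* (i) For $Y\in\mathcal N$, the operator $\mathrm{ad}(\Gamma+Y)$ is invertible on $\mathfrak n$ and on $\bar{\mathfrak n}$. Hence $\mathrm{Ad}(N)(\Gamma+Y)=\Gamma+Y+\mathfrak n$, and likewise for $\bar N$. In particular, there is $\bar n\in\bar N$ with $\mathrm{Ad}(\bar n)\xi=\Gamma+f_M$.

Suppose $\mathrm{Ad}(g)\xi\in\Gamma+Y+\mathfrak n$. For some $x\in N$, the element $xg\bar n^{-1}$ carries $\Gamma+f_M$ to $\Gamma+Y$. It fixes the semisimple part $\Gamma$, so it lies in $M$. Thus the set in (i) is $P\bar n$.

It remains to see that $\bar n$ lies in the open double coset. Write $P\bar n=P\dot v u$ with $v$ in the Weyl group and $u\in U$. Then $\mathrm{Ad}(u)\xi\in f+\mathfrak b$ and $\mathrm{Ad}(\dot vu)\xi\in\mathfrak p$. So $-v\alpha$ is a root of $\mathfrak p$ for every $\alpha\in\Delta$, and hence for every positive root $\alpha$. Therefore $\mathfrak p+\mathrm{Ad}(\dot v)\mathfrak u=\mathfrak g$, and $P\dot vU$ is open.

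(ii) Write $g_0=xm\bar n$ with $x\in N$ and $m\in M$. The $\mathfrak m$-component of $\mathrm{Ad}(g_0)\xi$ is $\Gamma+\mathrm{Ad}(m)f_M$. It is also the image under $\mathrm{Ad}(\dot w^{-1})$ of the $\mathfrak m'$-component of $\mathrm{Ad}(x_0)\xi\in f+\mathfrak b$. Hence $\mathrm{Ad}(m)f_M\in f_M+\mathfrak b_M$.

By Kostant's theorem [Ko, §1], $U_M$ acts simply transitively on the nilpotent elements of $f_M+\mathfrak b_M$. This holds over $\bar F$, and so also over $F$. Thus $u^{-1}m$ centralizes $f_M$ for some $u\in U_M$. The centralizer of the regular nilpotent element $f_M$ is the direct product of $Z_M$ and a subgroup of $\bar U_M$. This gives (ii). ∎

### 4.3. Approximate fibres

Fix a compact set $\mathcal K$ with $G=P\mathcal K$.

**Lemma 4.2.** *There is a constant $c$ such that the following holds for all large $j$. If $g\in\mathcal K$ and*
$$\mathrm{Ad}(g)\xi\in\Gamma+\mathrm{Ad}(M)\mathfrak m_j+\mathfrak n+\mathfrak g_j,\tag{4.1}$$
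*then $g\in Pg_0N'_{j-c}$.*

*Proof.* Consider the polynomial map
$$\phi\colon\mathfrak n'\to\mathfrak g/\mathfrak p,\qquad X\mapsto\mathrm{Ad}(g_0\exp X)\xi.$$
It vanishes at $0$, where its derivative is $X\mapsto[\mathrm{Ad}(g_0)X,\mathrm{Ad}(g_0)\xi]$. We have $\mathrm{Ad}(g_0)\mathfrak n'=\bar{\mathfrak n}$. The element $\mathrm{Ad}(g_0)\xi$ is $P$-conjugate to $\Gamma+f_M$, so it acts invertibly on $\mathfrak g/\mathfrak p$. The derivative is therefore bijective. Hence there is $e\ge0$ such that $\|X\|\le \mathrm{const}\cdot\|\phi(X)\|$ on $\mathfrak n'_e$.

Take a convergent sequence of elements of $\mathcal K$ satisfying (4.1) with $j\to\infty$. The corresponding terms in $\mathrm{Ad}(M)\mathfrak m_j$ converge. All homogeneous invariant polynomials of positive degree vanish at their limit, so that limit is nilpotent. By Lemma 4.1, the sequence converges to a point of $Pg_0$.

Since $Pg_0N'_e$ is open and $\mathcal K$ is compact, for large $j$ every solution of (4.1) has the form $g=p_1g_0\exp X$ with $p_1\in P$ and $X\in\mathfrak n'_e$. Here $p_1$ lies in a fixed compact set. So (4.1) gives $\|\phi(X)\|\le\mathrm{const}\cdot q^{-j}$, and the lemma follows. ∎

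## 5. Highly ramified twists II: a $K$-type in the induced representation

### 5.1. A key proposition

Let $\nu$ be an $F$-rational character of $M$ such that $\langle\nu,\beta^\vee\rangle\ne0$ for every absolute root $\beta$ of $N$. An example is $\nu=\det\mathrm{Ad}|_{\mathfrak n}$.

**Proposition 5.1.** *Let $\pi_1,\pi_2$ be irreducible $\psi$-generic representations of $M$ with the same central character. For every character $\eta$ of $F^\times$ of sufficiently large conductor,*
$$C_\psi(\pi_1\otimes\mu\cdot(\eta\circ\nu))=C_\psi(\pi_2\otimes\mu\cdot(\eta\circ\nu))$$
*as rational functions of the unramified character $\mu$ of $M$.*

For earlier cases see [CPSS, CST, DS]. The proof occupies §§5.2–5.4. By (2.2), we may prove the statement for $C^-_\psi$ instead.

### 5.2. Rescaling

Shrink $\mathfrak g_0$ so that $d\nu(\mathfrak m_0)\subseteq p^2\mathfrak o$. Choose $a_\eta\in F$ with $\eta(\exp x)=\psi_F(a_\eta x)$ on $p^2\mathfrak o$. Then $|a_\eta|\to\infty$ with the conductor of $\eta$. Write
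$$a_\eta=a_0y,\qquad y=y_0^2,\qquad|y|=q^{2n},$$
where $a_0$ belongs to a fixed set of representatives of $F^\times/F^{\times2}$. This set is finite, so we may fix $a_0$ and let $n\to\infty$.

Define $\Gamma\in\mathfrak m$ by $\mathbb B(\Gamma,X)=a_0\,d\nu(X)$ for $X\in\mathfrak m$. The hypothesis on $\nu$ says that the centralizer of $\Gamma$ is $M$, so Section 4 applies. The character $\chi=\eta\circ\nu$ satisfies
$$\chi(\exp X)=\psi_F(y\,\mathbb B(\Gamma,X))\qquad(X\in\mathfrak m_0).\tag{5.1}$$

Let $t\in A$ be the value at $y_0$ of the sum of the positive absolute coroots. Then $\alpha(t)=y$ for all $\alpha\in\Delta$. So $\psi_y(u):=\psi(tut^{-1})$ is the generic character attached to $yf$. Also $\dot w^{-1}t\dot w=z_tt$ with $z_t\in Z_M$.

Compose the two functionals of §2.1 with right translation by $t$, and substitute $x\mapsto txt^{-1}$. This gives
$$C^-_{\psi_y}(\sigma)=c(t)\,\omega_\sigma(z_t)\,C^-_\psi(\sigma),$$
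where $c(t)>0$ does not depend on $\sigma$. So we may replace $\psi$ by $\psi_y$.

Choose $d\ge0$ such that each $\pi_i$ has an $M_d$-fixed vector on which its $\psi$-Whittaker functional does not vanish. From now on $\pi$ is any unramified twist of $\pi_1$ or $\pi_2$, and $\sigma=\pi\otimes\chi$. The constants $c,c',c_0,c_1,c_2\ge0$ below do not depend on $\pi$ or $\eta$, and $n$ is large in terms of them and of $d$.

### 5.3. The $K$-type and its support

For a suitable $c_0$, the formula
$$\theta(\exp X)=\psi_F(y\,\mathbb B(\xi,X))$$
defines a character of $J:=G_{n+c_0}$. It equals $\psi_y$ on $J\cap U$, equals $\chi$ on $J\cap T$, and is trivial on $J\cap\bar U$.

**Lemma 5.2.** *There is $c_1$ such that, for large $n$, every $(J,\theta)$-eigenvector $\Phi\in I_P(\sigma)$ is supported in $Pg_0N'_{n-c_1}$.*

*Proof.* Let $g\in\mathcal K$ with $\Phi(g)\ne0$. Write
$$\mathrm{Ad}(g)\xi=\Gamma+Y+Z+\bar Z,\qquad Y\in\mathfrak m,\ Z\in\mathfrak n,\ \bar Z\in\bar{\mathfrak n}.$$
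Choose $c$ with $\mathrm{Ad}(\mathcal K^{-1})\mathfrak g_c\subseteq\mathfrak g_{c_0}$. For $X\in\mathfrak g_{n+c}$ we have
$$\Phi(\exp(X)g)=\psi_F(y\,\mathbb B(\mathrm{Ad}(g)\xi,X))\,\Phi(g).$$
Taking $X\in\mathfrak n_{n+c}$ gives $\bar Z\in\mathfrak g_{n-c'}$. Taking $X\in\mathfrak m_{n+c}$ and using (5.1) gives
$$\pi(\exp X)\Phi(g)=\psi_F(y\,\mathbb B(Y,X))\,\Phi(g).$$

We now use an argument of Howe [Ho]. The vector $\Phi(g)$ generates $\pi$. So for some $m\in M$, the projection of $\pi(m^{-1})\Phi(g)$ to the $M_d$-fixed vectors is non-zero. Hence $\psi_F(y\,\mathbb B(Y,\cdot))$ is trivial on $\mathfrak m_{n+c}\cap\mathrm{Ad}(m)\mathfrak m_d$.

The dual of an intersection of two lattices is the sum of their duals. After enlarging $c'$, we obtain
$$Y\in\mathfrak m_{n-c'}+\mathrm{Ad}(m)\mathfrak m_{2n-d-c'}.$$
For $n\ge d$, condition (4.1) therefore holds with $j=n-c'$. Apply Lemma 4.2. ∎

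### 5.4. Proof of Proposition 5.1

**5.4.1.** Let $\lambda_0$ be a $\psi$-Whittaker functional on $\pi$, and let $v_0$ be an $M_d$-fixed vector with $\lambda_0(v_0)=1$. Put $\lambda=\lambda_0\circ\pi(t)$ and $v=\pi(t)^{-1}v_0$. Then $\lambda$ is a $\psi_y$-Whittaker functional on $\sigma$, and
$$\lambda(\sigma(ut'\bar u)v)=\psi_y(u)\chi(t')\qquad(u\in U_M,\ t'\in T_d,\ \bar u\in t^{-1}\bar U_{M,d}\,t).\tag{5.2}$$
For large $n$, the group $t^{-1}\bar U_{M,d}\,t$ contains any given compact subset of $\bar U_M$.

As in [Ro], we average over $J\cap M$ with total mass one:
$$v_\theta=\int_{J\cap M}\theta(m)^{-1}\sigma(m)v\,dm.$$
By (5.2) and the decomposition of $J\cap M$ in §4.1, we have $\lambda(v_\theta)=1$.

Since $\theta$ is trivial on $J\cap\bar N$, there is a $(J,\theta)$-eigenvector $h\in I_{\bar P}(\sigma)$ supported on $\bar PJ=\bar P(J\cap N)$ with $h(1)=v_\theta$. Since $\theta=\psi_y$ on $J\cap N$,
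$$\Lambda_{\bar P}(h)=\mathrm{vol}(J\cap N).\tag{5.3}$$

**5.4.2.** By Lemma 4.1, write $g_0=u_0z_0\bar u_0$ with $u_0\in U$, $z_0\in Z_M$ and $\bar u_0\in\bar U$.

**Claim.** *For large $n$, the function $(x,x')\mapsto h(x\bar u_0x')$ on $N\times N'_{n-c_1}$ has compact support, and its composite with $\lambda$ does not depend on $\pi$.*

*Proof.* Let $\bar u_M$ be the image of $\bar u_0$ in $M=\bar P/\bar N$. Choose $c_2$ so that $G_{n-c_2}$ contains the conjugates of $G_{n-c_1}$ by $\bar u_0$ and by $\bar u_M$. Note that $J\subseteq G_{n-c_1}$.

The function vanishes unless $x\bar u_0x'=\bar p\,j$ with $\bar p\in\bar P$ and $j\in J$. In that case
$$x^{-1}\cdot\bar p\,\bar u_0^{-1}=\bar u_0\,x'j^{-1}\,\bar u_0^{-1}\in G_{n-c_2}.$$
The decomposition $N\bar P$ is unique. So $x\in N_{n-c_2}$, and the image $m$ of $\bar p$ in $M$ lies in $M_{n-c_2}\bar u_M$. We have
$$\lambda(h(x\bar u_0x'))=\delta_{\bar P}(m)^{1/2}\,\theta(j)\,\lambda(\sigma(m)v_\theta).$$

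The set $M_{n-c_2}\bar u_M$ is stable under right multiplication by $J\cap M$. For large $n$ it is contained in $U_MT_d\,(t^{-1}\bar U_{M,d}\,t)$. So (5.2) shows that $\lambda(\sigma(m)v_\theta)$ does not depend on $\pi$. ∎

**5.4.3.** Suppose that $\mathcal A^-$ converges at $\sigma$ and that $C^-_{\psi_y}$ is finite there. Then $\Phi=\mathcal A^-h$ is a $(J,\theta)$-eigenvector. By Lemma 5.2,
$$\Lambda_P(\Phi)=\int_{N'_{n-c_1}}\lambda(\Phi(u_0z_0\bar u_0x'))\,\psi_y(x_0x')^{-1}dx'.$$
By the equivariance of $\Phi$ and $\lambda$, the factor $u_0z_0$ comes out as $\omega_\pi(z_0)$ times a scalar independent of $\pi$. By the Claim,
$$\lambda(\Phi(\bar u_0x'))=\int_N\lambda(h(x\bar u_0x'))\,dx$$
is also independent of $\pi$.

Thus $\Lambda_P(\Phi)=\kappa\,\omega_\pi(z_0)$ with $\kappa$ independent of $\pi$. Now (2.1) and (5.3) give
$$\kappa\,\omega_\pi(z_0)\,C^-_{\psi_y}(\pi\otimes\chi)=\mathrm{vol}(J\cap N).$$
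In particular $\kappa\ne0$, and the local coefficient depends on $\pi$ only through $\omega_\pi$. This proves the proposition for a non-empty open set of $\mu$, and hence for all $\mu$. ∎

### 5.5. Comparison with Artin factors

For $r\subseteq\hat{\mathfrak n}$, the sum $\zeta_r$ of the weights of $r$ is an $F$-rational cocharacter of $Z_M$. Define a character of $F^\times$ by
$$\omega_{\pi,r}=(\omega_\pi\circ\zeta_r)\cdot\det(r|_{W_F}).$$
If $\pi$ is a constituent of $I_{B_M}^M(\mu)$, then $\omega_{\pi,r}=\det(r\circ\varphi_\mu)$, by functoriality of the correspondence for tori.

**Corollary 5.3.** *Let $\pi$ be irreducible and generic. Let $V$ be a Weil–Deligne representation with $\dim V=\dim r$ and $\det V=\omega_{\pi,r}$.*

*(i) The ratio $\gamma(s,\pi,r,\psi_F)/\gamma(s,V,\psi_F)$ does not depend on $\psi_F$.*

*(ii) Suppose $\langle\nu,\beta^\vee\rangle=b$ for all weights $\beta^\vee$ of $r$. For $\eta$ of sufficiently large conductor,*
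$$\gamma(s,\pi\otimes(\eta\circ\nu),r,\psi_F)=\gamma(s,V\otimes\eta^b,\psi_F).$$

*Proof.* Let $\pi$ be $\psi$-generic. Extend $\omega_\pi$ to a character $\mu$ of $T$, and let $\pi_0$ be the $\psi$-generic constituent of $I^M_{B_M}(\mu)$. Put
$$\varrho(s,r)=\gamma(s,\pi,r,\psi_F)/\gamma(s,\pi_0,r,\psi_F).$$
We first show that $\varrho$ is independent of $\psi_F$, and that it becomes $1$ when both representations are twisted by a sufficiently ramified $\eta\circ\nu$.

We may assume that $P$ is maximal and $r=r_i$, and we use induction on $m$. For $i\ge2$, both assertions follow from (G5) and the induction hypothesis. By (G4),
$$\prod_i\varrho(is,r_i)=C_\psi(\pi_s)/C_\psi(\pi_{0,s}).$$
The right side does not involve $\psi_F$, and it becomes $1$ after the twist by Proposition 5.1. This settles $i=1$.

By (G1), it remains to compare $V$ with $r\circ\varphi_\mu$. They have the same dimension and determinant. So their $\gamma$-factors vary in the same way with $\psi_F$, and they agree after a sufficiently ramified twist [De, §§4–5]. Finally, the conductor of $\eta^b$ tends to infinity with that of $\eta$, because $b\ne0$ and $F$ has characteristic zero. ∎

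## 6. Proof of the main theorem I: comparison of functional equations

**Theorem 6.1.** *Let $k$ be totally real or imaginary CM. Let $\mathbf P=\mathbf{MN}$ be a maximal parabolic subgroup of a quasi-split $k$-group satisfying $(*)$, and let $r=r_i$. Let $\Pi$ be a globally generic cuspidal representation of $\mathbf M(\mathbb A_k)$. Suppose that $\mathcal R$ is an admissible system and that, for almost all $v$, $\mathcal R_v$ is the composite of $r$ with the unramified parameter of $\Pi_v$. Then*
$$\gamma(s,\Pi_u,r,\psi')=\gamma(s,\mathcal R_u,\psi')$$
*for every finite place $u$ and every non-trivial additive character $\psi'$ of $k_u$.*

*Proof.* The characters $\det\mathcal R_v$ are the components of a Hecke character, and so are the $\omega_{\Pi_v,r}$. They agree at almost all places, hence at all finite places. So Corollary 5.3 applies to each pair $(\Pi_v,\mathcal R_v)$. By part (i) of that corollary, we may take $\psi'=\psi_u$.

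Let $\nu=\det\mathrm{Ad}|_{\mathfrak n}$. It pairs with every weight of $r$ to the same integer $b>0$. Let $\eta$ be a Hecke character of finite order which is trivial at the infinite places. For finite $v$ put
$$\delta_v(\eta)=\frac{\gamma(s,\Pi_v\otimes(\eta_v\circ\nu),r,\psi_v)}{\gamma(s,\mathcal R_v\otimes\eta_v^b,\psi_v)}.$$

Let $S_0\ni u$ be a finite set of finite places outside which all the data are unramified and the hypothesis on $\mathcal R_v$ holds. By (G1), $\delta_v(\eta)=1$ for $v\notin S_0$, even when $\eta_v$ is ramified.

Divide (G6) for $\Pi\otimes(\eta\circ\nu)$ by the functional equation of $\mathcal R\otimes\eta^b$ in Theorem 3.1. The partial $L$-functions cancel, leaving
$$\delta_\infty\prod_{v\in S_0}\delta_v(\eta)=1.\tag{6.1}$$
The ratio $\delta_\infty$ of the archimedean terms does not depend on $\eta$.

Finite order characters at finitely many places can be prescribed as components of a finite order Hecke character [AT, Chapter X]. First choose $\eta$ highly ramified at every place of $S_0$. Then Corollary 5.3 (ii) and (6.1) give $\delta_\infty=1$. Next choose $\eta$ trivial at $u$ and highly ramified at the other places of $S_0$. Then (6.1) gives $\delta_u(\eta)=1$, which is the assertion. ∎

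## 7. Proof of the main theorem II: globalization

### 7.1. Reductions

We return to the notation of §1.2. Embed $\tau$ in a representation induced from a supercuspidal representation $\tau'$. Then $\pi$ embeds in the representation induced from an irreducible summand of $\tau'\circ\iota$. This summand is generic by heredity of Whittaker models.

By (G2) and the additivity of Artin $\gamma$-factors, it suffices to prove part (i) when $\tau=\boxtimes_j\tau_j$ is supercuspidal, $P$ is maximal and $r=r_i$. By (G3), we may also replace $\tau$ by an unramified twist.

Embed $M/M_{\mathrm{der}}$ in a product of groups $\mathrm{Res}\,\mathrm{GL}_1$. Add these factors to $H$, and extend $\tau$ trivially to them. This changes neither $\pi$ nor $R\circ\varphi_\tau$, and it makes $\ker\iota$ finite. The weights $\iota\circ\beta^\vee$ of $R$ are then pairwise distinct.

### 7.2. The global data

**7.2.1.** Let $E/F$ be a finite Galois extension which splits $G$ and contains the $E_j$. Put $D=\mathrm{Gal}(E/F)$.

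By Krasner's lemma and weak approximation, $E$ contains a dense totally real number field. The compositum of its $D$-conjugates is dense, totally real and $D$-stable. Choose distinct primes $p_1,p_2,p_3\equiv-1\pmod{8p}$, and adjoin to this compositum the elements $\sqrt{-p_i}\in\mathbb Q_p$. Call the resulting CM field $k_E$. Put
$$k=k_E^D,\qquad k_j=k_E\cap E_j.$$
Then $\mathrm{Gal}(k_E/k)=D$. The inclusion $k\subset F$ defines a place $u$ with $k_u=F$ and $k_j\otimes_kF=E_j$.

Each $k_j$ is imaginary CM. Its real subfield contains $\mathbb Q(\sqrt{p_1p_2},\sqrt{p_1p_3})$, so $4\mid[k_j^+:\mathbb Q]$. We have $k_j=k_j^+(\sqrt{-p_1})=k_j^+(\sqrt{-p_2})$. Hence $k_j/k_j^+$ is unramified at all finite places and split above $p$.

**7.2.2.** Let $\pi$ be $\psi$-generic. Choose the pinning of $G$ which, together with $\psi_u$, defines $\psi$. After composing $\iota$ with an inner automorphism of $H$, we may assume that $\iota$ preserves pinnings.

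Now $G$, $P$, $H$ and $\iota$ are determined by based root data with an action of $D$. They therefore come from objects $\mathbf G$, $\mathbf P$, $\mathbf H$ and $\iota$ over $k$. Here $\mathbf P$ is maximal and $\mathbf H=\prod_j\mathrm{Res}_{k_j/k}\mathrm{GL}_{n_j}$. The character $\psi$ is the component at $u$ of a global generic character.

**7.2.3.** Fix a CM type of $k$. It induces a CM type of each $k_j$.

**Lemma 7.1.** *For each embedding in the CM type of $k_j$, prescribe a set of $n_j$ distinct integers. There is a regular algebraic, conjugate self-dual, cuspidal representation $\Sigma_j$ of $\mathrm{GL}_{n_j}(\mathbb A_{k_j})$ with these Hodge–Tate numbers, whose component above $u$ is an unramified twist of $\tau_j$.*

*Proof.* Let $\mathrm U$ be the definite unitary group of §3.2 for $k_j/k_j^+$. At the place $v$ of $k_j^+$ given by the inclusion in $E_j$, it is $\mathrm{GL}_{n_j}(E_j)$. Let $W$ be the irreducible representation of the compact group $\mathrm U_\infty$ that corresponds to the prescribed integers.

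By [BK, Chapter 6], there is a representation $\kappa_v$ of a compact open subgroup $K_v$ such that every irreducible representation containing $\kappa_v$ is an unramified twist of $\tau_j$.

Choose the level $K^v$ so small that $\mathrm U_\infty K_vK^v$ meets $\mathrm U(k_j^+)$ trivially. This compact group then embeds as an open subset of the compact automorphic quotient. Hence some automorphic representation of $\mathrm U$ contains $W\otimes\kappa_v$. Let $\Sigma_j$ be its base change, given by Theorem 3.3. It is cuspidal because it has a supercuspidal component. ∎

Put $\Sigma=\boxtimes_j\bigl(\Sigma_j\otimes|\det|^{(1-n_j)/2}\bigr)$, a cuspidal representation of $\mathbf H(\mathbb A_k)$. After an unramified twist of $\tau$, we have $\Sigma_u=\tau$.

### 7.3. The compatible system

Write ${}^L\mathbf H=\hat H\rtimes D$, where $D$ permutes the factors of $\hat H=\prod_j\mathrm{GL}_{n_j}^{[k_j:k]}$. The representation $R$ is defined over $\mathbb Q$.

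Let $\rho_j$, acting on $V_j$, be the $\lambda$-adic representation attached to $\Sigma_j$ by Theorem 3.2. The group $\mathcal G_k$ acts on
$$\mathrm{Ind}_{k_j}^k V_j=\bigoplus_{g\in\mathcal G_k/\mathcal G_{k_j}}gV_j,$$
and it permutes the summands through $D$. Choosing bases of the summands gives a homomorphism $\rho\colon\mathcal G_k\to\hat H\rtimes D$, well defined up to $\hat H$-conjugacy.

Local parameters for a restriction of scalars are defined by the same recipe. So Theorem 3.2 shows that $\mathcal R:=\{R\circ\rho\}_\lambda$ satisfies
$$\mathcal R_v\cong R\circ\varphi_{\Sigma_v}\qquad\text{for all finite }v.\tag{7.1}$$

**Lemma 7.2.** *For a suitable choice of the integers in Lemma 7.1, $\mathcal R$ is an admissible system.*

*Proof.* *Compatibility.* On $\mathcal G_{k_E}$, the representation $R\circ\rho$ is an algebraic representation applied to conjugates of the $\rho_j$. So it is semisimple and de Rham, with Hodge–Tate numbers independent of $\lambda$. At a place where $k_E/k$ and $\Sigma$ are unramified, it is unramified, or crystalline if the place divides $\ell$.

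The coefficients of its Frobenius polynomials are polynomials over $\mathbb Q$ in those of the $\rho_j$ and in the inverses of their determinants. Thus $\mathcal R$ is weakly compatible.

*Purity.* Since $r$ is irreducible, the group $Z(\hat H)^D=\prod_j\mathbb G_m$ acts on $R$ by a character $(z_j)\mapsto\prod z_j^{d_j}$. Each $\rho_j$ is pure of weight $n_j-1$. Hence $\mathcal R$ is pure of weight $a=\sum_jd_j(n_j-1)$.

*Regularity.* Let $\varsigma$ belong to the CM type of $k$. The integers prescribed at the embeddings of the $k_j$ above $\varsigma$ form a cocharacter of the diagonal torus of $\hat H$. It may be any strictly dominant cocharacter. Its pairings with the weights of $R$ are the Hodge–Tate numbers of $\mathcal R$ at $\varsigma$.

These weights are distinct by §7.1. So the pairings are distinct as soon as the cocharacter avoids finitely many hyperplanes, and we choose it so. At the conjugate embedding each Hodge–Tate number $h$ is replaced by $a-h$, so $\mathcal R$ is regular there too.

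*Polarization.* Fix a complex conjugation $c\in\mathcal G_{k^+}$ and write $g^c=cgc$. Since $k_E$ is CM, $c$ fixes each $k_j^+$, and $g$ and $g^c$ have the same image in $D$.

Take the symmetric pairing (3.1) on $V_j$. Extend it to $\mathrm{Ind}\,V_j$ by declaring distinct summands orthogonal and setting
$$\langle gx,g^cx'\rangle=\mathrm{cyc}(g)^{1-n_j}\langle x,x'\rangle\qquad(g\in\mathcal G_k,\ x,x'\in V_j).$$
This is well defined by (3.1). Replacing $g$ by $g^c$ shows that it is symmetric. Use orthonormal bases of the summands to define $\rho$. Then
$$\rho(g^c)=\bigl(\mathrm{cyc}(g)^{1-n_j}\bigr)_j\cdot\vartheta(\rho(g)),\tag{7.2}$$
where $\vartheta$ is the inverse transpose on $\hat H$ and the identity on $D$.

The space of $R$ carries a non-degenerate symmetric form with
$$(R(g)x,R(\vartheta g)x')=(x,x')\qquad(g\in\hat H\rtimes D).$$
To see this, work over $\mathbb C$. Average a real inner product over the compact form $\prod \mathrm U(n_j)^{[k_j:k]}\rtimes D$, on which $\vartheta$ is complex conjugation. This gives an invariant Hermitian form which is real on the real points. Its associated bilinear form is symmetric and satisfies the identity on the compact form, and hence everywhere by Zariski density.

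By (7.2), this form satisfies (3.1) for $R\circ\rho$ with multiplier $\mathrm{cyc}^{-a}$. Extend the multiplier to $\mathcal G_{k^+}$ as $\mathrm{cyc}^{-a}\,\omega_{k/k^+}^{a+1}$, where $\omega_{k/k^+}$ is the quadratic character of $k/k^+$. It takes the value $-1$ on every complex conjugation. ∎

### 7.4. End of the proof

*Proof of part (i).* Pull back the cusp forms in $\Sigma$ along $\iota$. We obtain a space of cusp forms on $\mathbf M(\mathbb A_k)$ with a central character, and such a space is semisimple.

Cuspidal representations of general linear groups are globally generic for every generic character, and $\iota$ identifies the maximal unipotent subgroups. So some irreducible summand $\Pi$ of this space is globally generic for the character of §7.2.2.

For finite $v$, $\Pi_v$ is a summand of $\Sigma_v\circ\iota$. At $u$ it is the unique $\psi$-generic summand, so $\Pi_u=\pi$. At almost all $v$, its unramified parameter is ${}^L\iota\circ\varphi_{\Sigma_v}$.

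By (7.1) and Lemma 7.2, Theorem 6.1 applies. It gives
$$\gamma(s,\pi,r,\psi_F)=\gamma(s,\mathcal R_u,\psi_F)=\gamma(s,R\circ\varphi_\tau,\psi_F).\qquad∎$$

*Proof of part (ii).* First let $\tau$ be tempered, and put $V=R\circ\varphi_\tau$. The poles of $L(s,V)$ lie in $\mathrm{Re}\,s\le0$, and those of $L(1-s,V^\vee)$ lie in $\mathrm{Re}\,s\ge1$. So the expression for $\gamma(s,V,\psi_F)$ in §1.1 is in lowest terms. The assertion follows from part (i) and §2.3.

In general, $\tau$ is the Langlands quotient attached to an essentially tempered representation $\tau'$ of a Levi subgroup, and $\varphi_\tau$ is the image of $\varphi_{\tau'}$. Then $\pi$ is the Langlands quotient attached to a generic summand of $\tau'\circ\iota$. Both families of factors are the same products of shifted tempered factors. ∎

### 7.5. An example

Let $G$ be split and simply connected of type $E_n$, with $n=6,7,8$, and let $M$ be of type $A_{n-1}$. The group $\hat M$ acts faithfully on $r_1$, and its image is $\wedge^3\mathrm{GL}_n(\mathbb C)$. This defines $\iota\colon M\to\mathrm{GL}_n$ with $R=\wedge^3$.

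The pull-back of cusp forms in §7.4 works over any number field. Combining (G6), the Main Theorem and its archimedean counterpart [Sh85], we obtain the functional equation in the form predicted by Langlands.

**Corollary 7.3.** *Let $\Sigma$ be a cuspidal representation of $\mathrm{GL}_n$ over a number field, with $n=6,7,8$. Then $L(s,\Sigma,\wedge^3)=\prod_vL(s,\wedge^3\varphi_{\Sigma_v})$, the product being over all places, satisfies*
$$L(s,\Sigma,\wedge^3)=\prod_v\varepsilon(s,\wedge^3\varphi_{\Sigma_v},\psi_v)\cdot L(1-s,\Sigma^\vee,\wedge^3).$$
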